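\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\oO}{\mathcal{O}}
\newcommand{\aA}{\mathcal{A}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dR}{\mathbf{R}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
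\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

\title[Growth of GV cohomology]{Non-vanishing and super-exponential growth of Gopakumar-Vafa cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the cohomology of the perverse sheaf of vanishing cycles on the moduli space of one dimensional stable sheaves on a projective Calabi-Yau 3-fold. This is the space of BPS states from which Gopakumar-Vafa (GV) invariants are defined. We show that it is non-zero for every sufficiently large integral class in any closed cone interior to the movable cone of curves, and that its dimension grows there faster than any exponential function of the degree. This proves the asymptotic form of the lattice weak gravity conjecture for these spaces. The result holds for every simply connected Calabi-Yau 3-fold, and in general for Calabi-Yau orientations.
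\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $X$ be a smooth projective Calabi-Yau (CY) 3-fold. Gopakumar and Vafa~\cite{GV} attached to each class $\beta\in H_2(X,\Z)$ a finite dimensional space of BPS states, and obtained their integer invariants as super-traces on it. In the definition of Maulik-Toda~\cite{MT}, this space is the vanishing cycle cohomology of a moduli space of one dimensional sheaves. Toda~\cite{Tod} proved that the construction is unaffected by wall-crossing and by flops. For local surfaces a detailed structure theory is now available, see~\cite{MS,DHKSV,Zha}.

For compact $X$ the most basic questions are which classes $\beta$ carry BPS states, and how many. There are two predictions. Both concern the \textit{movable cone}
\[
\Mov_1(X)\subset H_2(X,\R),
\]
which is the dual of the pseudo-effective cone of divisors.
\begin{enumerate}
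\item The lattice weak gravity conjecture~\cite{HRR}, applied to M-theory on $X$ as in~\cite{AHR,GHMMR}, predicts that the lattice points of $\Mov_1(X)$ carry BPS states.
\item Black hole entropy predicts about $\exp(c\,d^{3/2})$ states in degree $d$, see~\cite{KKV}. In particular the growth should be faster than exponential, in contrast to that for local del Pezzo surfaces.
\end{enumerate}
The evidence in the literature comes from computations in examples, by mirror symmetry~\cite{GHMMR}, by direct study of moduli spaces~\cite{KKV,HKK}, and by wall-crossing near the Castelnuovo bound~\cite{LR,AFKPS}. Constructing curves of class $\beta$ is not enough, because a non-zero perverse sheaf can have zero cohomology, and the moduli spaces are very singular and reducible. In this paper we prove (i) for large classes, together with super-exponential growth, with no assumption on the Picard number or the construction of $X$.

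\subsection{GV cohomology}\label{subsec:def}
Fix an ample divisor on $X$. For $\beta\in H_2(X,\Z)$, let $M_\beta$ be the projective moduli scheme of one dimensional stable sheaves $F$ with fundamental class $\beta$ and $\chi(F)=1$. It carries a natural $d$-critical structure.

We fix an \textit{orientation}, by which we mean a square root $K^{1/2}_{\vir}$ of the virtual canonical line bundle on the moduli stack of objects of $D^b(X)$. One exists by~\cite{JU}. By~\cite{BBDJS} it determines a Verdier self-dual perverse sheaf $\phi_\beta$ on $M_\beta$.

\begin{defi}
The GV cohomology of $X$ in class $\beta$ is
\[
\HH_\beta(X):=H^{\ast}(M_\beta,\phi_\beta).
\]
\end{defi}

Some restriction on the orientation is needed in GV theory. In~\cite{MT,Tod} it is required to be a CY orientation, i.e.\ to be trivial locally over the Chow variety. We use only the following weaker condition.
\begin{itemize}
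\item[(O)] Either $H^1(X,\Z/2)=0$, or $K^{1/2}_{\vir}$ is trivial on the subvariety $\Pic^{g(C)}(C)\subset M_{[C]}$ for every smooth connected curve $C\subset X$.
\end{itemize}
If $X$ is simply connected, every orientation satisfies (O).

\subsection{Results}
Fix a norm $\lvert-\rvert$ on $H_2(X,\R)$. Our main theorem is the following.

\begin{thm}\emph{(Theorem~\ref{thm:main})}\label{intro:main}
Let $X$ be a smooth projective CY 3-fold with an orientation satisfying \emph{(O)}. Let $\mathcal{C}\subset H_2(X,\R)$ be a closed cone such that $\mathcal{C}\setminus\{0\}$ lies in the interior of $\Mov_1(X)$. Then for every $\kappa>0$, the inequality
\[
\dim\HH_\beta(X)\ \ge\ e^{\kappa\lvert\beta\rvert}
\]
holds for all but finitely many $\beta\in H_2(X,\Z)$ with image in $\mathcal{C}$.
\end{thm}

No divisibility of $\beta$ is required, and its torsion part is arbitrary. The following consequences are immediate.

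\begin{cor}
Under the assumptions of Theorem~\ref{intro:main}, we have the following.
\begin{enumerate}
\item The classes $\beta$ with $\HH_\beta(X)\ne0$ generate the group $H_2(X,\Z)$.
\item If $X$ has Picard number one, then $\HH_\beta(X)\neq0$ for all but finitely many classes of positive degree.
\item For every integral $\beta$ in the interior of $\Mov_1(X)$, the series $\sum_{k\ge1}\dim\HH_{k\beta}(X)\,t^k$ has radius of convergence zero.
\end{enumerate}
\end{cor}

The cone in Theorem~\ref{intro:main} cannot be enlarged in general. For the elliptic fibration in~\cite[Section~3.2]{Tod}, the fiber class lies on the boundary of $\Mov_1(X)$, and $M_\beta\cong X$ for all its positive multiples. Outside the cone we have the following vanishing.

\begin{prop}\emph{(Corollary~\ref{cor:sharp})}
Suppose that every prime divisor on $X$ has movable class. If $\beta\notin\Mov_1(X)$, then $\HH_\beta(X)=0$ unless $\beta$ is proportional to a flopping curve on some minimal model of $X$.
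\end{prop}

Theorem~\ref{intro:main} falls short of the predictions in three respects. It does not reach the exponent $d^{3/2}$. The finite set of exceptions is not effective. Finally, it concerns the space of states and not its super-traces, so it does not imply that the numerical invariants $n_{g,\beta}$ are non-zero.

\subsection{Idea of the proof and related works}
After some flops, we realize $\beta$ by a line bundle $L$ on a smooth ample surface $D\subset X$ which is an isolated point of the Noether-Lefschetz locus of $L$. The stable sheaves on $D$ with determinant $L$ form a closed subset $Z\subset M_\beta$. We choose $L$ close to the boundary of the ample cone of $D$. This rules out the large families of higher rank bundles on curves in $D$, and makes $Z$ an irreducible component along which $M_\beta$ is smooth in codimension one. It follows that $\dim \HH_\beta(X)$ is at least the rank of the intersection pairing of the singular variety $Z$.

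We then bound this rank by wall-crossing for pairs on $D$. The wall terms do not vanish, but they localize on a canonical curve, and they do not affect top degree integrals of transcendental classes. These integrals therefore agree with integrals over the Hilbert scheme $D^{[m]}$, where $m$ is of order $\lvert\beta\rvert^2$. The result is an exponential lower bound whose rate tends to infinity with the degree of $D$.

The existence of isolated Noether-Lefschetz points is due to Voisin~\cite{Voi}, who used it to prove the integral Hodge conjecture for $X$. The idea that surfaces rigidified by a flux, together with points on them, account for entropy comes from physics~\cite{MSW,DM}. A numerical relation between curves and two dimensional sheaves is proved in~\cite{FT}. Our wall-crossing argument is modeled on Mochizuki's work~\cite{Moc}, and uses reduced classes~\cite{KT,STV}, cosection localization~\cite{KL} and virtual non-abelian localization~\cite{HL}. Lemma~\ref{lem:fiber} is a variant of the classical isotropy argument for Hitchin fibers; see~\cite{MS,Yua} for related estimates.

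\subsection{Plan of the paper}
Section~\ref{sec:gv} contains general facts on GV cohomology. In Section~\ref{sec:nl} we construct the pairs $(D,L)$, and in Section~\ref{sec:Z} we study the component $Z$. In Section~\ref{sec:wc} we compare integrals over $Z$ and over $D^{[m]}$. In Section~\ref{sec:proof} we prove Theorem~\ref{intro:main}.

\subsection{Notation and convention}
We work over $\C$. A CY 3-fold is a smooth projective 3-fold $X$ with $K_X\cong\oO_X$ and $H^1(\oO_X)=0$, so that $\Pic(X)=H^2(X,\Z)$. Line bundles are often written additively. For a projective variety $Z$, we denote by $\rho(Z)$ the rank of the cap product
\[
\cap[Z]\colon H^{\ast}(Z,\Q)\to H_{\ast}(Z,\Q).
\]
For a quasi-smooth derived stack $\fX$ of finite type, $\oO^{\vir}_{\fX}$ is the class $\sum_i(-1)^i[\pi_i\oO_{\fX}]$ in the Grothendieck group of coherent sheaves on its truncation.

\section{GV cohomology}\label{sec:gv}
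In this section we recall the invariance properties of $\HH_\beta(X)$, and give a criterion for a component of $M_\beta$ to contribute to it.

\subsection{Wall-crossing and flops}
Let $X\stackrel{f}{\to}Y\leftarrow X^{\dag}$ be a flop. Then $X^\dag$ is again a smooth CY 3-fold~\cite{Kol}. We identify $H_2(X,\Z)$ and $H_2(X^\dag,\Z)$ with $H_2$ of the common open subset. This identifies the movable cones.

Bridgeland's equivalence $D^b(X)\simeq D^b(X^\dag)$ is the identity on sheaves supported in the common open subset. By the moving lemma, the K-theory class of a one dimensional sheaf is a combination of classes of such sheaves. So the equivalence preserves the class $\beta\in H_2(X,\Z)$. We give $X^\dag$ the orientation transported by the equivalence.

\begin{thm}\emph{(\cite{Tod})}\label{thm:toda}
Up to isomorphism, $\HH_\beta(X)$ does not depend on the polarization. If $f_\ast\beta$ is not numerically trivial, then $\HH_\beta(X)\cong\HH_\beta(X^\dag)$.
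\end{thm}

The results of~\cite{Tod} are stated for numerical invariants, so we indicate how this form is contained in their proofs. For a twisted stability condition $\sigma$ and a nearby one $\sigma^+$, the proof of~\cite[Theorem~5.7]{Tod} gives a canonical isomorphism
\[
\phi_{M_\sigma}\stackrel{\cong}{\to}\dR q_{\ast}\phi_{M_{\sigma^+}},\qquad q\colon M_{\sigma^+}\to M_\sigma .
\]
The CY condition enters there only to provide one orientation on a stack containing both semistable loci. The map is checked to be an isomorphism analytic locally on $M_\sigma$, where all orientations are isomorphic since the stabilizer groups are connected. The proof of~\cite[Theorem~6.8]{Tod} shows that Bridgeland's equivalence identifies the $d$-critical moduli stacks on $X$ and $X^\dag$ for suitable twisted stability conditions. Taking cohomology gives Theorem~\ref{thm:toda}.

Recall that a big real divisor class in the closed movable cone of divisors becomes nef after finitely many flops~\cite{Kaw}.

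\begin{cor}\label{cor:sharp}
Suppose that every prime divisor on $X$ has movable class. If $\beta\notin\Mov_1(X)$ is not proportional to a flopping curve on any minimal model, then $\HH_\beta(X)=0$.
\end{cor}
\begin{proof}
There is a big movable class which is negative on $\beta$. On a model where it is nef, $M_\beta$ is empty. Now apply Theorem~\ref{thm:toda}.
\end{proof}

\subsection{Components which are smooth in codimension one}

\begin{lem}\label{lem:extend}
Let $\phi$ be a Verdier self-dual perverse sheaf on a projective scheme $M$, and $Z\subset M$ a closed subvariety of dimension $n$. Let $Z^\circ\subset Z$ be a smooth subset which is open in $M$. Suppose that
\[
\dim(Z\setminus Z^\circ)\le n-2,\qquad \phi|_{Z^\circ}\cong\Q[n].
\]
Then $\dim H^\ast(M,\phi)\ge\rho(Z)$.
\end{lem}
\begin{proof}
Put $W=Z\setminus Z^\circ$. Since $\phi$ is perverse, $H^j_W(M,\phi)=0$ for $j<-\dim W$, and in particular for $j\le-n+1$. Hence
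\[
\Hom(\Q_Z[n],\phi)=H^{-n}_Z(M,\phi)\cong H^{-n}(Z^\circ,\phi)=\Q .
\]
A generator and its Verdier dual give morphisms
\[
\Q_Z[n]\to\phi\to\mathbb{D}(\Q_Z[n]),
\]
both of which are isomorphisms over $Z^\circ$. Their composition is a non-zero element of $H_{2n}(Z,\Q)=\Q\cdot[Z]$. Therefore $\cap[Z]$ factors through $H^\ast(M,\phi)$.
\end{proof}

\section{Noether-Lefschetz surfaces}\label{sec:nl}
In this section we realize large movable classes by line bundles on surfaces in a minimal model of $X$.

\subsection{Movable classes}

\begin{lem}\label{lem:model}
Let $\beta_0$ be a real class in the interior of $\Mov_1(X)$. After replacing $X$ by the result of finitely many flops, there exist a very ample divisor $A$, a big class $\lambda\in H^2(X,\R)$, a closed subset $T\subset X$ with $\dim T\le1$, and $c>0$ such that
\[
\beta_0=A\cdot\lambda,\qquad \lambda\cdot B\ge c\,A\cdot B
\]
for every integral curve $B\not\subset T$.
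\end{lem}
\begin{proof}
By~\cite{LX}, $\beta_0$ is the positive product $\langle N^2\rangle$ of a big movable real divisor class $N$. The positive product is one third of the derivative of the volume function, so it is preserved by flops. We may thus assume that $N$ is nef, and then $\beta_0=N^2$.

By the cone and base point free theorems, $N=\sum a_iN_i$ with $a_i>0$, where the $N_i$ are pull-backs of very ample divisors under one birational morphism $f\colon X\to Y$. Since $N^2\cdot E=\beta_0\cdot E>0$ for every prime divisor $E$, the morphism $f$ is small. Let $T$ be its exceptional locus.

We claim that $N\cdot\colon H^2(X,\R)\to H^4(X,\R)$ is bijective. Suppose that $N\cdot G=0$. A general $S_i\in\lvert N_i\rvert$ is smooth and disjoint from $T$, so $N|_{S_i}$ is ample. The Hodge index theorem gives $G^2\cdot S_i\le0$. As $\sum a_i\,G^2\cdot S_i=0$, we get $G|_{S_i}=0$. The restriction $H^2(X,\R)\to H^2(S_i,\R)$ is injective by the Lefschetz hyperplane theorem for semismall maps~\cite{dCM}. So $G=0$, and the claim holds.

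If $A$ is an ample $\Q$-divisor close to $N$, then by the claim the solution $\lambda$ of $A\cdot\lambda=\beta_0$ is close to $N$. The augmented base locus of $N$ is $T$. Hence $\lambda-cA$ is big with stable base locus in $T$, for $A$ close to $N$ and small $c>0$. Finally we rescale $A$, $\lambda$ and $c$ so that $A$ is very ample.
\end{proof}

\subsection{Construction of surfaces}\label{subsec:DL}
Let $X,A,\lambda,T,c$ satisfy the conclusion of Lemma~\ref{lem:model}. We rescale $\beta_0$, $\lambda$ and $c$ so that $A\cdot\beta_0=1$. For a smooth member $i\colon D\hookrightarrow X$ of $\lvert rA\rvert$, we write
\[
H=A|_D,\qquad K=K_D=rH,\qquad\Lambda=i^\ast\Pic(X).
\]
We have $H^1(\oO_D)=0$, and
\begin{align}\label{eq:pg}
p_g:=h^0(K)=\frac{A^3}{6}r^3+O(r).
\end{align}
The normal bundle of $D$ is $K$. For $\ell\in H^1(\Omega_D)$, contraction with Kodaira-Spencer classes gives a linear map
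\[
\mu_\ell\colon H^0(K)\to H^2(\oO_D)
\]
between spaces of dimension $p_g$. It is the first order obstruction for $\ell$ to remain of type $(1,1)$. It vanishes if $\ell$ comes from $X$. The following is the main step in the proof of~\cite[Theorem~2]{Voi}.

\begin{thm}\emph{(\cite{Voi})}\label{thm:voisin}
There are arbitrarily large integers $r$ such that a general $D\in\lvert rA\rvert$ has a class $\ell\in H^1(\Omega_D)$ for which $\mu_\ell$ is surjective.
\end{thm}

\begin{prop}\label{prop:DL}
For arbitrarily large $r$, there exist $\eta>0$, an open cone $\mathcal{U}\ni\beta_0$ and $d_0$ with the following property. Let $\beta\in H_2(X,\Z)$ have image in $\mathcal U$ and degree $d=A\cdot\beta\ge d_0$. Then there exist a smooth $D\in\lvert rA\rvert$ with $D\cap T$ finite, and $L\in\Pic(D)$ with $i_\ast L=\beta$, such that:
\begin{itemize}
\item[(a)] $\mu_L$ is bijective, and in particular $L\notin\Lambda$;
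\item[(b)] $L-\eta dH$ is ample;
\item[(c)] $L^2\ge c^2d^2/(25r^2)$;
\item[(d)] every integral curve $B\subset D$ with $H\cdot B\le H\cdot K$ has class in $\Lambda$;
\item[(e)] if $\sum m_iC_i\in\lvert L\rvert$ with $C_i$ integral, then $4m_i\,K\cdot C_i\le L\cdot C_i$.
\end{itemize}
\end{prop}
\begin{proof}
Take $r\gg0$ as in Theorem~\ref{thm:voisin} and a very general $D_0\in\lvert rA\rvert$. Then $D_0\cap T$ is finite, and $\Pic(D_0)=\Lambda$ by the Noether-Lefschetz theorem. The function $\det\mu_v$ is a non-zero homogeneous polynomial on the space of $(1,1)$-classes $v$ with $i_\ast v=0$. So it is non-zero at a real class $v$, and $v^2<0$ by the Hodge index theorem. We have $(i^\ast\lambda/r)^2=\lambda\cdot\beta_0/r$, which exceeds $c^2/(20r^2)$ for $r\gg0$. Hence we can rescale $v$ so that
\[
\ell_0:=\frac{i^\ast\lambda}{r}+v\quad\text{satisfies}\quad \ell_0^2=\frac{c^2}{20r^2}.
\]
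Then $i_\ast\ell_0=\beta_0$, the map $\mu_{\ell_0}$ is bijective, and $\ell_0\cdot B=\lambda\cdot B/r>0$ for every curve $B\subset D_0$. So $\ell_0$ is a K\"ahler class by~\cite{DP}. Choose $\eta>0$ such that $\ell_0-\eta H$ is still K\"ahler, and put $\Delta=\max\{H\cdot K,\,4r/\eta\}$.

The map $i_\ast\colon H^2(D_0,\Z)\to H_2(X,\Z)$ is surjective by the Lefschetz theorem. Hence if $\beta/d$ is close to $\beta_0$ and $d\gg0$, there is $L\in H^2(D_0,\Z)$ with $i_\ast L=\beta$ and $L/d$ close to $\ell_0$. As $\mu_{\ell_0}$ is bijective, the implicit function theorem gives a surface $D$ near $D_0$ on which the parallel transport of $L$ has type $(1,1)$. By shrinking $\mathcal{U}$ and increasing $d_0$, we can make $(D,L/d)$ arbitrarily close to $(D_0,\ell_0)$. Then $D\cap T$ is finite, (a) and (b) hold by openness, and
\begin{align}\label{eq:Lsq}
\frac{c^2d^2}{25r^2}\le L^2\le\frac{c^2d^2}{16r^2}.
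\end{align}
Also every curve on $D$ of degree at most $\Delta$ has class in $\Lambda$. Otherwise a limit of such curves would be a curve on $D_0$ with class outside $\Lambda$. This proves (c) and (d).

It remains to prove (e). If $C_i\notin\Lambda$, then $m_i\le d/\Delta$, and (b) gives
\[
4m_i\,K\cdot C_i\le\eta d\,H\cdot C_i\le L\cdot C_i .
\]
Suppose that $C_i\in\Lambda$. Then $H\cdot C_i$ is a positive multiple of $r$. By hard Lefschetz, $\beta=dA\cdot\lambda'$ with $\lambda'$ close to $\lambda$, so we may assume that $\lambda'-\lambda+cA/2$ is ample. Then
\[
L\cdot C_i=\frac dr\,\lambda'\cdot C_i\ \ge\ \frac{cd}{2r}\,H\cdot C_i\ \ge\ \frac{cd}2 .
\]
Thus $m_i\le L^2/(L\cdot C_i)\le 2L^2/(cd)$ and $K\cdot C_i\le 2r^2(L\cdot C_i)/(cd)$. Together with (\ref{eq:Lsq}), these give (e).
\end{proof}

In the next two sections, $(D,L)$ is as in Proposition~\ref{prop:DL}, and stability is taken with respect to $A$. The notation $d\gg0$ means that $d$ exceeds a constant depending only on $X,A,r,\eta$. By (b), Kodaira vanishing and Castelnuovo-Mumford regularity, for $d\gg0$ the line bundle $L$ is very ample, has no higher cohomology, and separates any prescribed number of points. In particular
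\begin{align}\label{eq:dimL}
\dim\lvert L\rvert=\frac{L^2-rd}{2}+p_g .
\end{align}
We denote by $g=1+(L^2+rd)/2$ the arithmetic genus of the members of $\lvert L\rvert$.

\section{One dimensional sheaves on Noether-Lefschetz surfaces}\label{sec:Z}
Let $Z\subset M_\beta$ be the closed subscheme of stable sheaves on $D$ with determinant $L$ and $\chi=1$. It is a fine moduli space, with the support morphism
\[
\pi\colon Z\to\lvert L\rvert .
\]
In this section we show that Lemma~\ref{lem:extend} applies to $Z$.

\subsection{Fixing the determinant}\label{subsec:det}
For $v=(L',\chi)\in\Pic(D)\times\Z$, let $\fM(v)$ be the open and closed part of the derived moduli stack of pure one dimensional sheaves $F$ on $D$ on which $c_1(F)=L'$ and $\chi(F)=\chi$. It is quasi-smooth, and its cotangent complex satisfies
\[
H^{-1}(\bL|_F)=\Ext^2(F,F)^\vee=\Hom(F,F\otimes K).
\]
Since $H^1(\oO_D)=0$, each component of the derived Picard stack of $D$ is the product of $B\C^\ast$ with $\Spec\Sym(H^0(K)[1])$. The derived determinant of~\cite{STV} therefore gives a morphism
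\[
\theta\colon\fM(v)\to\Spec\Sym(H^0(K)[1]).
\]
Equivalently, we have functions $\theta_\tau$ of degree $-1$, linear in $\tau\in H^0(K)$. They are additive under direct sums. The differential of the determinant is the trace, so
\begin{align}\label{eq:dtheta}
d\theta_\tau|_F=\tau\cdot\mathrm{id}_F\in\Hom(F,F\otimes K).
\end{align}

\begin{lem}\label{lem:inj}
If $c_1(F)\notin\Lambda$, then $\tau\mapsto\tau\cdot\mathrm{id}_F$ is injective.
\end{lem}
\begin{proof}
Some component of the support of $F$ has class outside $\Lambda$. By (d), it is not contained in any member of $\lvert K\rvert$.
\end{proof}

Hence for $L'\notin\Lambda$, the derived fiber $\fM^0(v):=\theta^{-1}(0)$ is quasi-smooth. It has the same truncation as $\fM(v)$, and its virtual dimension is larger by $p_g$. In particular $Z$ has a perfect obstruction theory of virtual dimension
\[
n:=L^2+1+p_g=\dim\lvert L\rvert+g .
\]
So every irreducible component of $Z$ has dimension at least $n$.

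\subsection{Dimension estimates}

\begin{lem}\label{lem:fiber}
Let $C=\sum m_iC_i\in\lvert L\rvert$, where the $C_i$ are distinct integral curves. Then
\[
\dim\pi^{-1}(C)\le g+\epsilon(C),\qquad\epsilon(C):=\frac12\sum_im_i(m_i-1)\,K\cdot C_i .
\]
\end{lem}
\begin{proof}
Choose $\tau\in H^0(K)$ whose zero curve $B$ meets $C_{\rm red}$ transversally. For $F\in\pi^{-1}(C)$, consider the skew form
\[
\omega(u,u')=\int_D\tau\wedge\tr(u\circ u'),\qquad u,u'\in\Ext^1_D(F,F).
\]
Let $W\subset\pi^{-1}(C)$ be a smooth locally closed subvariety, and $\mathcal{F}$ the universal sheaf on $W\times D$. By the description of the Chern character in terms of Atiyah classes, $\omega|_W$ is a constant multiple of the image of $\tau$ under the correspondence $\ch_2(\mathcal F)$. This correspondence is represented by a cycle on $W\times C$. So it factors through the normalization of $C_{\rm red}$, which has no 2-forms. Hence $T_FW$ is isotropic for $F\in W$, and
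\[
2\dim W\le\dim\Ext^1_D(F,F)+\dim\ker\omega .
\]

By Serre duality, $\ker\omega$ is the kernel of $\tau\colon\Ext^1_D(F,F)\to\Ext^1_D(F,F\otimes K)$. The sequence $0\to F\to F\otimes K\to F\otimes K|_B\to0$ therefore gives
\[
\dim\ker\omega=1-\dim\Hom(F,F\otimes K)+\dim\Hom(F|_B,F|_B).
\]
Riemann-Roch gives
\begin{align}\label{eq:ext1}
\dim\Ext^1_D(F,F)=L^2+1+\dim\Hom(F,F\otimes K).
\end{align}
The sheaf $F|_B$ has length $m_i$ at each of the $K\cdot C_i$ points of $B\cap C_i$. Thus $2\dim W\le L^2+2+\sum m_i^2\,K\cdot C_i$, as claimed.
\end{proof}

Let $U\subset\lvert L\rvert$ be the open set of curves which are smooth or have exactly one singular point, a node. Put $Z^\circ=\pi^{-1}(U)$. Since $\lvert L\rvert$ contains a Lefschetz pencil, the complement of $U$ has codimension at least two. The members of $U$ are integral for $d\gg0$. Indeed, if $C_1+C_2\in\lvert L\rvert$ with both terms non-zero and effective, the Hodge index theorem and (b) give
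\[
C_1\cdot C_2\ge\frac{(L\cdot C_1)(L\cdot C_2)}{L^2}\ge\frac{\eta d}2>1 .
\]

\begin{prop}\label{prop:codim}
For $d\gg0$ we have $\dim(Z\setminus Z^\circ)\le n-2$.
\end{prop}
\begin{proof}
Over reduced curves this follows from Lemma~\ref{lem:fiber}, as $\epsilon(C)=0$. The non-reduced curves $C=\sum m_iC_i$ form finitely many families $S$, indexed by the $m_i$ and the classes of the $C_i$. We must show that
\begin{align}\label{eq:goal}
\dim\lvert L\rvert-\dim S\ge\epsilon(C)+2 .
\end{align}
Put $R=C-C_{\rm red}$ and $y=L\cdot R$. By (e) we have $\epsilon(C)\le y/8$.

Suppose first that $y\ge2(r+2)d$. The line bundle $\oO_{C_i}(C_i)=\omega_{C_i}\otimes K^{-1}$ is special. Clifford's theorem for integral Gorenstein curves gives $\dim\lvert C_i\rvert\le\max\{0,C_i^2/2+1\}$. Also $C_i^2\le(L\cdot C_i)^2/L^2\le L\cdot C_i$, and there are at most $d$ components. Hence
\[
\dim S\le\sum_i\dim\lvert C_i\rvert\le\frac{L^2-y}2+d .
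\]
By (\ref{eq:dimL}) we obtain
\[
\dim\lvert L\rvert-\dim S-\epsilon(C)\ge\frac{3y}8-\frac{(r+2)d}2\ge\frac{(r+2)d}4\ge2 .
\]

Suppose next that $y<2(r+2)d$. Then $H\cdot R\le2(r+2)/\eta$ by (b). So $\epsilon(C)\le r(H\cdot R)^2$ is bounded by an integer $\epsilon_0$ independent of $d$. The map $C\mapsto C_{\rm red}$ has finite fibers, so $\dim S\le\dim\lvert L-R\rvert$. For $d\gg0$, any $\epsilon_0+2$ points of $R$ impose independent conditions on $\lvert L\rvert$. This gives (\ref{eq:goal}).
\end{proof}

\subsection{Smoothness and vanishing cycles}

\begin{lem}\label{lem:smooth}
For $d\gg0$, the scheme $M_\beta$ is smooth of dimension $n$ along $Z^\circ$, and $Z^\circ$ is open in $M_\beta$. Moreover $Z$ is irreducible of dimension $n$, and $[Z]^{\vir}=[Z]$.
\end{lem}
\begin{proof}
Let $F\in Z^\circ$ have support $C$. We first show that
\begin{align}\label{eq:higgs}
\Hom(F,F\otimes K)=H^0(K)\cdot\mathrm{id}_F .
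\end{align}
If $F$ is invertible on $C$, the left hand side is $H^0(K|_C)=H^1(L|_C)^\vee$. Otherwise $\mathcal{E}nd(F)=\mathcal{H}om(\mathfrak{m},\oO_C)$, where $\mathfrak m$ is the ideal of the node, and the left hand side is $H^1(\mathfrak m\otimes L|_C)^\vee$. This again equals $H^1(L|_C)^\vee$, as $L$ is globally generated. Since $L$ has no higher cohomology, $H^1(L|_C)\cong H^2(\oO_D)$. Now (\ref{eq:higgs}) follows from Lemma~\ref{lem:inj}.

Let $\mathcal F$ be a deformation of $F$ on $X$ over $\C[\varepsilon]/(\varepsilon^2)$, and let $f\in H^0(\oO_X(D))$ define $D$. The map $f\colon\mathcal F\to\mathcal F(D)$ vanishes modulo $\varepsilon$. By (\ref{eq:higgs}) it equals $\varepsilon\tau$ for some $\tau\in H^0(K)$. So $\mathcal F$ is a flat sheaf on the first order deformation of $D$ defined by $\tau$, and its determinant extends $L$ to this deformation. Thus $\mu_L(\tau)=0$, and $\tau=0$ by (a).

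It follows that $T_FM_\beta=\Ext^1_D(F,F)$, which has dimension $n$ by (\ref{eq:ext1}). Since $\dim_FZ\ge n$, the schemes $M_\beta$ and $Z$ are smooth and equal near $F$.

By Proposition~\ref{prop:codim}, $Z^\circ$ is dense in $Z$. By Lemma~\ref{lem:fiber}, each component of $Z^\circ$ dominates $U$. The general fiber of $\pi$ is $\Pic^g(C)$, so $Z$ is irreducible. It is generically smooth of the expected dimension, whence $[Z]^{\vir}=[Z]$.
\end{proof}

\begin{thm}\label{thm:Z}
Suppose that $H^1(X,\Z/2)=0$, or that $K_{\vir}^{1/2}$ is trivial on $\Pic^{g(C)}(C)$ for all smooth connected curves $C\subset X\setminus T$. Then for $d\gg0$ we have
\[
\dim\HH_\beta(X)\ge\rho(Z).
\]
\end{thm}
\begin{proof}
Since $Z^\circ$ is a smooth open subset of $M_\beta$, we have $\phi_\beta|_{Z^\circ}=\mathcal L[n]$. Here $\mathcal L$ is a rank one local system with monodromy in $\{\pm1\}$, whose associated line bundle is $K^{1/2}_{\vir}\otimes K_{Z^\circ}^{-1}$. By Lemma~\ref{lem:extend} and Proposition~\ref{prop:codim}, it is enough to show that $\mathcal L$ is trivial.

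The set $U$ is simply connected, and $\pi$ is smooth at some point of each fiber over $U$. By~\cite[Lemma~1.5]{Nor}, $\pi_1(Z^\circ)$ is generated by the fundamental group of a general fiber $J=\Pic^g(C)$. So it is enough to show that the class
\[
[\mathcal L|_J]\in H^1(J,\Z/2)=H^1(C,\Z/2)
\]
vanishes.

A general $C$ is disjoint from $T$, and $K_{Z^\circ}|_J$ is trivial. Under the second assumption, $\mathcal L|_J$ is thus a unitary local system with trivial associated line bundle, so it is trivial.

In any case $[\mathcal L|_J]$ is invariant under the monodromy of a Lefschetz pencil. The vanishing cycles are non-zero modulo two, as the nodal members are irreducible. By the Picard-Lefschetz formula, $[\mathcal L|_J]$ vanishes on them. They generate the kernel of the surjection $H_1(C,\Z)\to H_1(D,\Z)=H_1(X,\Z)$. So $[\mathcal L|_J]$ comes from $H^1(X,\Z/2)$, and vanishes under the first assumption.
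\end{proof}

\section{Wall-crossing formula for transcendental integrals}\label{sec:wc}
In this section we bound $\rho(Z)$ in terms of the Hilbert schemes of points on $D$. We fix a section $\sigma\in H^0(K)$ with smooth connected zero curve $\Gamma$, and a point $x\in D\setminus\Gamma$.

\subsection{Moduli stacks of pairs}
For $v=(L',\chi)$ with $L'$ non-zero and effective, put
\[
d(v)=H\cdot L',\qquad m(v)=\chi+\frac{L'\cdot(L'+K)}2 .
\]

\begin{defi}
We call $v=(L',\chi)$ admissible if $L'\notin\Lambda$ and $\chi<-r\,d(v)$.
\end{defi}

Let $\fP(v)$ be the derived stack of pairs $(F,s)$ with $F\in\fM(v)$ and $s\in H^0(F)$. The morphism $\fP(v)\to\fM(v)$ is quasi-smooth, because $H^2(F)=0$. For admissible $v$, its base change $\fP^0(v)$ to $\fM^0(v)$ is therefore a quasi-smooth stack.

For $\delta>0$, a pair is \textit{$\delta$-semistable} if $s\ne0$ and every non-zero subsheaf $F'\subset F$ satisfies
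\begin{align}\label{eq:stab}
\frac{\chi(F')+\delta(F')}{H\cdot c_1(F')}\le\frac{\chi+\delta}{d(v)} .
\end{align}
Here $\delta(F')=\delta$ if $s$ factors through $F'$, and $\delta(F')=0$ otherwise. We recall some standard facts from~\cite{LeP,He}.

The semistable locus is a GIT quotient stack with a projective good moduli space. Outside a finite set of \textit{walls} $\delta$, it is a projective scheme which is locally constant in $\delta$. For such $\delta$ we write $P_\delta(v)\subset\fP(v)$ and $P^0_\delta(v)\subset\fP^0(v)$ for the semistable loci. We write $\delta=0+$ and $\delta=\infty$ for the two extreme chambers, and $\delta\pm$ for the chambers adjacent to a wall $\delta$.

At a wall, the Harder-Narasimhan filtrations for $\delta\pm$ define two $\Theta$-stratifications of the $\delta$-semistable locus of $\fP^0(v)$, with open strata $P^0_{\delta\pm}(v)$. The centers of the other strata parametrize direct sums $(F_1,s)\oplus F_2$. As derived stacks they are
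\begin{align}\label{eq:center}
\fY=(\theta_1+\theta_2)^{-1}(0)\to P_{\delta\pm}(v_1)\times\fM^{ss}(v_2).
\end{align}
Here $\theta_1,\theta_2$ are the maps $\theta$ of the two factors, and $\fM^{ss}$ is the locus of semistable sheaves. The classes $v_i=(L_i,\chi_i)$ satisfy
\begin{align}\label{eq:wall}
v=v_1+v_2,\qquad d(v_i)>0,\qquad\frac{\chi_2}{d(v_2)}=\frac{\chi+\delta}{d(v)}>\frac{\chi}{d(v)} .
\end{align}

\subsection{Tautological classes}
Let $\bF$ be the universal sheaf on $\fP(v)\times D$. Using the derived restriction to $x$, we put
\[
\oO(1)=\det(\bF|_x),\qquad h=c_1(\oO(1)),\qquad\bG=\bF\otimes\oO(1).
\]
Let $V=H^{2,0}(D)\oplus H^{0,2}(D)$. Its elements restrict to zero on every curve in $D$. Let $\aA$ be the free commutative $\C$-algebra generated by symbols $\gamma_j(\alpha)$ of degree $j\ge1$, linear in $\alpha\in V$. We evaluate these symbols on moduli spaces of pairs by
\[
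\gamma_j(\alpha)=\int_D\ch_{j+1}(\bG)\cdot\alpha\ \in H^{2j}.
\]
The same expression vanishes for $j\le0$. On the Hilbert scheme $D^{[m]}$ we evaluate them by the same formula, with $\bG$ replaced by the derived dual $\oO_{\Xi}^\vee$ of the structure sheaf of the universal subscheme $\Xi$.

\begin{lem}\label{lem:infty}
The space $P_\infty(v)$ is empty if $m(v)<0$. Otherwise its truncation has a morphism to $D^{[m(v)]}$, under which $\gamma_j(\alpha)$ pulls back to $\gamma_j(\alpha)$.
\end{lem}
\begin{proof}
The points of $P_\infty(v)$ are the pairs for which $s$ has zero dimensional cokernel. By~\cite[Proposition~B.8]{PT}, their moduli scheme is the relative Hilbert scheme of $m(v)$ points on the universal curve $\mathcal B$ over $\lvert L'\rvert$. There is an exact sequence
\[
0\to\oO_{\mathcal B}\to\bF\to\mathcal{E}xt^2(\oO_\Xi,\oO(-\mathcal B))\to0 .
\]
Hence $h$ is the hyperplane class of $\lvert L'\rvert$, and
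\[
\ch(\bG)=e^h-e^{-L'}+e^{-L'}\ch(\oO_\Xi^\vee).
\]
The lemma follows, since $L'\cdot\alpha=0$.
\end{proof}

\subsection{Localization}
We use the following virtual non-abelian localization formula.

\begin{thm}\emph{(\cite{HL})}\label{thm:HL}
Let $\fX$ be a quasi-smooth derived quotient stack of finite type, with a $\Theta$-stratification having open stratum $\fX^{ss}$ and centers $\fY_a$. Suppose that $\fX$, $\fX^{ss}$ and the $\fY_a$ have proper good moduli spaces. Then for every perfect complex $E$ on $\fX$,
\[
\chi(\fX,E)=\chi(\fX^{ss},E)+\sum_a\chi(\fY_a,E\otimes\mathbb E_a).
\]
Here
\[
\mathbb E_a=\Sym(\bL^-\oplus(\bL^+)^\vee)\otimes\det(\bL^+)^\vee[-\rk\bL^+],
\]
and $\bL^\pm$ are the parts of $\bL_{\fX}|_{\fY_a}$ of positive and negative weight.
\end{thm}

Each weight space of $\mathbb E_a$ is perfect, and only the weight zero part of $E\otimes\mathbb E_a$ contributes. For the centers (\ref{eq:center}), the weights are those for the scalar automorphisms of $F_2$. The complexes $\bL^\pm$ are dual to
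\begin{align}\label{eq:normal}
\dR\!\Hom([\oO_D\to F_1],F_2),\qquad\dR\!\Hom(F_2,F_1)[1],
\end{align}
in some order. In particular they are defined on all of $\fP(v_1)\times\fM(v_2)$.

The next lemma is a simple case of cosection localization~\cite{KL}.

\begin{lem}\label{lem:cosection}
Let $\fX$ be a quasi-smooth stack of finite type, and $f$ a function of degree $-1$ on it. Then $\oO^{\vir}_{\fX}$ is a combination of coherent sheaves supported on the set of points $y$ where $df|_y\in H^{-1}(\bL_{\fX}|_y)$ vanishes.
\end{lem}
\begin{proof}
Multiplication by $f$ is a differential on $\bigoplus_i\pi_i\oO_{\fX}$, and $\oO^{\vir}_{\fX}$ is the alternating sum of its homology sheaves. Smooth locally, $\oO_{\fX}$ is the Koszul complex of a map $\mathcal E\to\oO$ on a smooth scheme, and $f$ is a section of its kernel. If $df|_y\ne0$, then $f$ spans a direct summand of $\mathcal E$ near $y$. The Koszul complex is then the tensor product of the exterior algebra on $f$ with another Koszul complex. So multiplication by $f$ is exact near $y$.
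\end{proof}

\subsection{The wall terms}
Fix $\alpha_1,\dots,\alpha_k\in V$. For $\xi\in K_0(D^k)$, put
\[
\langle\xi\rangle=\int_{D^k}\ch(\xi)\cdot(\alpha_1\boxtimes\dots\boxtimes\alpha_k).
\]
This vanishes if $\xi$ is supported on the locus where the $i$-th coordinate lies in $\Gamma$, for some $i$. Moreover it depends only on the numbers $\chi(D^k,\xi\otimes G)$ for perfect complexes $G$. Indeed, numerical and homological equivalence agree on products of complex surfaces~\cite{Kle}.

Let $\psi^a$ be the $a$-th Adams operation, written as a combination of Schur functors of degree $a$. Let $\bG_i$ be the pull-back of $\bG$ to $\fP(v)\times D^k$ by the $i$-th projection. Suppose that $v$ is admissible, $\delta$ is not a wall, and $E$ is a K-theory class of perfect complexes on $\fP(v)$. For positive integers $a_1,\dots,a_k$, define
\[
J_\delta(v,E)=\Bigl\langle\dR p_\ast\Bigl(E\otimes\bigotimes_{i=1}^k\psi^{a_i}\bG_i\Bigr)\Bigr\rangle,\qquad p\colon P^0_\delta(v)\times D^k\to D^k .
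\]
By the virtual Riemann-Roch theorem~\cite{FG},
\begin{align}\label{eq:GRR}
J_\delta(v,E)=\int_{[P^0_\delta(v)]^{\vir}}\ch(E)\td(T^{\vir})\prod_{i=1}^k\Bigl(\sum_{j\ge1}a_i^{j+1}\gamma_j(\alpha_i)\Bigr).
\end{align}
So $J_\delta(v,E)$ is a polynomial in $a_1,\dots,a_k$. By Lemma~\ref{lem:infty}, $J_\infty(v,E)$ vanishes if $m(v)<0$, and otherwise has degree at most $2m(v)+k$.

\begin{prop}\label{prop:wall}
Let $v$ be admissible. If $m(v)<0$, then $J_\delta(v,E)=0$. If $m(v)\ge0$, then $J_\delta(v,E)-J_\infty(v,E)$ has degree less than $2m(v)+k$.
\end{prop}
\begin{proof}
We argue by induction on $d(v)$. In this proof we write $d,d_i,m,m_1$ for $d(v),d(v_i),m(v),m(v_1)$.

Let $\delta$ be a wall. Apply Theorem~\ref{thm:HL} to both stratifications of the product of the $\delta$-semistable locus with $D^k$. We find that $J_{\delta+}(v,E)-J_{\delta-}(v,E)$ is a signed sum of terms
\begin{align}\label{eq:term}
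\Bigl\langle\dR p_\ast\Bigl(\oO_{\fY}^{\vir}\otimes\mathbb E\otimes E\otimes\bigotimes_i\psi^{a_i}\bG_i\Bigr)\Bigr\rangle,
\end{align}
one for each center (\ref{eq:center}). We claim that each term is either zero, or equal to $J_{\delta\pm}(v_1,E')$, where $E'$ is independent of the $a_i$, the class $v_1$ is admissible, and
\begin{align}\label{eq:m1}
m_1<m\,d_1/d .
\end{align}
By (\ref{eq:m1}), we have $m_1<0$ if $m\le0$, and $m_1<m$ if $m>0$. So the claim and the induction hypothesis imply the proposition. We prove the claim in two cases.

\emph{Case 1: $L_2\notin\Lambda$.} We apply Lemma~\ref{lem:cosection} to the function $\theta_\sigma$ of the second factor, regarded as a function on $\fY$. By (\ref{eq:dtheta}), its differential vanishes at $(F_1,s)\oplus F_2$ only if there is $\tau\in H^0(K)$ with
\[
\tau\cdot\mathrm{id}_{F_1}=0,\qquad(\sigma-\tau)\cdot\mathrm{id}_{F_2}=0 .
\]
Then $\tau=\sigma$ by Lemma~\ref{lem:inj}. So $F_1$ is an $\oO_\Gamma$-module, and the image of $s$ is $\oO_\Gamma$. We have $\chi(\oO_\Gamma)=-K^2=-r\,H\cdot\Gamma$ and $H\cdot\Gamma\le d$. The inequality (\ref{eq:stab}) for $\oO_\Gamma\subset F_1\oplus F_2$ now gives $-r\le\chi/d$. This contradicts admissibility. Hence $\oO^{\vir}_{\fY}=0$.

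\emph{Case 2: $L_2\in\Lambda$.} Then $L_1\notin\Lambda$, and $\chi_1/d_1<\chi/d$ by (\ref{eq:wall}). So $v_1$ is admissible. By Lemma~\ref{lem:inj}, the fibers $(\theta_1+t\theta_2)^{-1}(0)$ for $t\in\mathbb A^1$ form a quasi-smooth family with constant truncation. Comparing $t=1$ with $t=0$, we get
\[
\oO^{\vir}_{\fY}=\oO^{\vir}_{P^0_{\delta\pm}(v_1)}\boxtimes\oO^{\vir}_{\fM^{ss}(v_2)} .
\]
By Lemma~\ref{lem:cosection} applied to $\theta_\sigma$, the second factor is represented by a combination $\mathcal G$ of coherent sheaves on the reduced closed substack $\mathcal N$ of sheaves annihilated by $\sigma$. If $L_2$ is not a multiple of $K$, then $\mathcal N$ is empty and (\ref{eq:term}) vanishes. So we assume that $L_2$ is a multiple of $K$.

Over $\mathcal N$, the sheaf $F_2$ is supported on $\Gamma$. In particular $\det(F_2|_x)$ is trivial. So $\bG$ is the direct sum of the sheaf $\bG$ of the first factor and a sheaf supported on $\Gamma$. Adams operations are additive, and every term involving the second summand is killed by $\langle-\rangle$. The first summand has weight zero. By the projection formula, (\ref{eq:term}) equals $J_{\delta\pm}(v_1,E')$ with
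\[
E'=\dR q_\ast\bigl(\mathcal G\otimes(\mathbb E\otimes E)_0\bigr),\qquad q\colon\fP(v_1)\times\mathcal N\to\fP(v_1).
\]
Here $(-)_0$ is the weight zero part. It is defined over all of $\fP(v_1)$ by (\ref{eq:normal}) and the direct sum map. The push-forward is perfect, because $\mathcal N$ has a proper good moduli space.

It remains to check (\ref{eq:m1}). We have $L_2=(d_2/H^2)H$, so
\[
m-m_1=\chi_2+d_2\Bigl(\frac{2d-d_2}{2H^2}+\frac r2\Bigr).
\]
By (\ref{eq:wall}) and the Hodge index inequality $(L')^2\le d^2/H^2$,
\[
\frac{\chi_2}{d_2}>\frac\chi d=\frac md-\frac{(L')^2}{2d}-\frac r2\ge\frac md-\frac d{2H^2}-\frac r2 .
\]
Therefore $m-m_1>d_2m/d+d_1d_2/(2H^2)$, which gives (\ref{eq:m1}).
\end{proof}

\subsection{Comparison with Hilbert schemes}
We return to the class $L$, of degree $d$. Let $\rho_m(D)$ be the rank of the bilinear form
\begin{align}\label{eq:form}
\aA\times\aA\to\C,\qquad(u,u')\mapsto\int_{D^{[m]}}uu' .
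\end{align}

\begin{thm}\label{thm:compare}
Let $d\gg0$, and let $v=(L,\chi)$ be admissible with $\chi\equiv1\pmod d$. Put $m=m(v)$ and $e=\dim\lvert L\rvert-m$, and suppose that $m,e\ge0$. Then for all $u\in\aA$,
\begin{align}\label{eq:compare}
\int_{[P^0_{0+}(v)]^{\vir}}h^e\,u=\int_{D^{[m]}}u .
\end{align}
Moreover we have $\rho(Z)\ge\rho_m(D)/(2m+1)$.
\end{thm}
\begin{proof}
The virtual dimension of $P^0_\delta(v)$ is $\chi+L^2+p_g=2m+e$. So we may assume that $u=\prod_{i=1}^k\gamma_{j_i}(\alpha_i)$ with $\sum j_i=2m$. Take $E=([\oO(1)]-1)^e$. By (\ref{eq:GRR}), the integral of $h^eu$ over $[P^0_\delta(v)]^{\vir}$ is the coefficient of $\prod a_i^{j_i+1}$ in $J_\delta(v,E)$. This monomial has degree $2m+k$. By Proposition~\ref{prop:wall}, the integral is independent of $\delta$.

Over a dense open subset of $D^{[m]}$, the scheme $P^0_\infty(v)$ is a $\mathbb P^e$-bundle, and so it is smooth of the expected dimension there. Hence $h^e\cap[P^0_\infty(v)]^{\vir}$ pushes forward to $[D^{[m]}]$. Together with Lemma~\ref{lem:infty}, this proves (\ref{eq:compare}).

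Since $\chi\equiv1\pmod d$, semistable sheaves of class $v$ are stable, and tensoring with a power of $H$ identifies their moduli space with $Z$. Let $\bF_Z$ be a universal sheaf of class $v$, and $\mathcal W$ its derived push-forward to $Z$. The space $P^0_{0+}(v)$ parametrizes stable sheaves with a non-zero section. So it is the derived projective bundle $q\colon\mathbb P(\mathcal W)\to Z$. Let $\zeta$ be its hyperplane class. By Lemma~\ref{lem:smooth},
\begin{align}\label{eq:segre}
q_\ast(\zeta^i\cap[P^0_{0+}(v)]^{\vir})=c_{i+1-\chi}(-\mathcal W)\cap[Z].
\end{align}

We have $\ch(\bF)=e^\zeta q^\ast\ch(\bF_Z)$. As $\bF_Z$ has rank zero, the class $h$ is pulled back from $Z$. So each $u\in\aA$ of degree at most $2m$ evaluates to $\sum_{i=0}^{2m}\zeta^i\,q^\ast u_i$, where $u_i\in H^\ast(Z,\C)$ depends linearly on $u$. Suppose that $u_i\cap[Z]=0$ for all $i$. Then by (\ref{eq:compare}), (\ref{eq:segre}) and the projection formula, $u$ lies in the kernel of (\ref{eq:form}). Homogeneous elements of degree greater than $2m$ also lie in this kernel. Therefore $\rho_m(D)\le(2m+1)\rho(Z)$.
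\end{proof}

\section{Super-exponential growth}\label{sec:proof}
In this section we estimate $\rho_m(D)$ and prove Theorem~\ref{intro:main}.

\subsection{Integrals over Hilbert schemes}
Let $\fa_n(\alpha)$, for $n\ne0$ and $\alpha\in H^\ast(D)$, be the Nakajima operators on $\bigoplus_mH^\ast(D^{[m]})$, in the conventions of~\cite{LQW}. They satisfy
\[
[\fa_n(\alpha),\fa_{n'}(\alpha')]=-n\,\delta_{n+n',0}\,(\alpha,\alpha').
\]
The operators with $n>0$ kill the vacuum $\lvert0\rangle$. The adjoint of $\fa_n(\alpha)$ for the intersection pairing is $(-1)^n\fa_{-n}(\alpha)$.

A class $\alpha\in V$ has zero product with $K$ and $c_2(D)$. Its push-forward along a small diagonal is the sum of the classes $[x]\otimes\dots\otimes\alpha\otimes\dots\otimes[x]$. So the formula of~\cite[Theorem~4.6]{LQW} for Chern character operators says that, up to a sign depending only on $j$, multiplication by $\gamma_j(\alpha)$ is
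\begin{align}\label{eq:LQW}
\frac1{j!}\sum_{n_0+\dots+n_j=0}\fa_{n_0}(\alpha)\,\fa_{n_1}([x])\cdots\fa_{n_j}([x]).
\end{align}

\begin{prop}\label{prop:hilb}
Put $p=p_g-1$. If $m\ge p\ge1$, then
\[
\rho_m(D)\ge\frac{2^{\sqrt{pm}-p-1}}{m^2}.
\]
\end{prop}
\begin{proof}
Let $\mathbf 1=\exp(\fa_{-1}(1))\lvert0\rangle$, which is the sum of the unit classes of all the Hilbert schemes. For $u\in\aA$ put
\[
I(u)=\sum_{m'\ge0}\int_{D^{[m']}}u=(\mathbf 1,u\cdot\mathbf 1).
\]
If $u$ is homogeneous, only the term $m'=\deg u/2$ contributes.

The operators $\fa_n([x])$ commute with each other and with all $\fa_{n'}(\alpha)$ for $\alpha\in V$. For $n>0$ we have $\fa_n([x])\mathbf 1=-\delta_{n,1}\mathbf 1$. In computing $I(u)$ we move them to the right for $n>0$ and to the left for $n<0$. This replaces $\fa_{\pm1}([x])$ by $\mp1$, and all other $\fa_n([x])$ by zero. Then (\ref{eq:LQW}) turns $\gamma_j(\alpha)$ into an operator
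\[
b_j(\alpha)=\sum_{0<\lvert n\rvert\le j}c_{j,n}\,\fa_n(\alpha),\qquad c_{j,j}\ne0,\quad c_{j,-j}\ne0 .
\]
The operators $\fa_{\pm1}(1)$ commute with each other and with the $b_j(\alpha)$, so we may now replace $\mathbf 1$ by the vacuum. Thus $I(u)$ is given by Wick's formula, with two point function
\begin{align}\label{eq:two}
I(\gamma_j(\alpha)\gamma_{j'}(\alpha'))=-(\alpha,\alpha')\sum_{n>0}n\,c_{j,n}\,c_{j',-n}.
\end{align}
For $1\le j,j'\le k$, the sums in (\ref{eq:two}) form a product of invertible triangular matrices, hence an invertible matrix.

Choose dual bases $\tau_0,\dots,\tau_p$ of $H^{2,0}(D)$ and $\tau_0',\dots,\tau_p'$ of $H^{0,2}(D)$. Put $k=\lfloor\sqrt{m/p}\rfloor$ and $t=pk$. Let $W$ and $W'$ be the spans of the $\gamma_j(\tau_i)$ and of the $\gamma_j(\tau_i')$ respectively, for $1\le j\le k$ and $1\le i\le p$. Both spaces have dimension $t$ and are isotropic for (\ref{eq:two}), and they are perfectly paired with each other. By Wick's formula, $I(uu')$ is a perfect pairing between $\Sym^tW$ and $\Sym^tW'$. Its rank is $\binom{2t-1}{t}\ge2^{t-1}$.

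The degrees occurring in these two spaces lie between $1$ and $kt\le m$. So there are degrees $a,a'\le m$ such that the corresponding block of the pairing has rank at least $2^{t-1}/m^2$. As this block is non-zero, $a+a'=2(m-s)$ for an integer $s\ge0$. Multiply $u$ by $\gamma_1(\tau_0)^s$ and $u'$ by $\gamma_1(\tau_0')^s$. By Wick's formula this multiplies $I(uu')$ by a non-zero constant, and it makes the total degree equal to $2m$. Thus a non-zero multiple of the block is a restriction of (\ref{eq:form}). Finally $t\ge\sqrt{pm}-p$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{thm}\label{thm:main}
Let $X$ be a CY 3-fold with an orientation satisfying \emph{(O)}, and let $\mathcal C$ be a closed cone with $\mathcal C\setminus\{0\}$ in the interior of $\Mov_1(X)$. For every $\kappa>0$, we have $\dim\HH_\beta(X)\ge e^{\kappa\lvert\beta\rvert}$ for all but finitely many $\beta\in H_2(X,\Z)$ with image in $\mathcal C$.
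\end{thm}
\begin{proof}
By compactness, it is enough to prove the inequality for large $\beta$ in some open cone around a given interior class $\beta_0$.

We first pass to the model in Lemma~\ref{lem:model}. An interior class is not contracted by any flop, so by Theorem~\ref{thm:toda} this does not change $\HH_\beta$. We enlarge $T$ so that all the flops are isomorphisms outside $T$. Flops preserve the fundamental group, and the derived equivalences are the identity on sheaves supported outside $T$. So (O) implies the assumption of Theorem~\ref{thm:Z} on the new model.

Normalize $A\cdot\beta_0=1$ as in Subsection~\ref{subsec:DL}. Note that $A$ and $c$ do not depend on $r$. By (\ref{eq:pg}), the number
\[
\kappa_r:=\frac{c\log2}{r}\sqrt{\frac{p_g-1}{200}}
\]
tends to infinity with $r$. Fix $r$ as in Proposition~\ref{prop:DL} with $\kappa_r>2\kappa\lvert\beta_0\rvert$. Shrink the cone $\mathcal U$ so that $\lvert\beta\rvert\le2\lvert\beta_0\rvert\,A\cdot\beta$ on it.

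Let $\beta$ have image in $\mathcal U$ and degree $d\gg0$, and let $(D,L)$ be given by Proposition~\ref{prop:DL}. By (c) we have $L^2/8\ge d+1$. So there is an integer $m$ with
\[
\frac{L^2}8\le m\le\frac{L^2}4,\qquad\chi:=m-\frac{L^2+rd}2\equiv1\pmod d .
\]
For $d\gg0$ we have $\chi<-rd$ and $m\le\dim\lvert L\rvert$. Hence Theorem~\ref{thm:compare} applies to $v=(L,\chi)$. Combining it with Theorem~\ref{thm:Z} and Proposition~\ref{prop:hilb}, we obtain
\[
\dim\HH_\beta(X)\ \ge\ \rho(Z)\ \ge\ \frac{2^{\sqrt{(p_g-1)m}-p_g}}{m^2(2m+1)} .
\]
By (c) and the Hodge index theorem, $c^2d^2/(200r^2)\le m\le d^2$. Therefore
\[
\log\dim\HH_\beta(X)\ \ge\ \kappa_rd-6\log d-O(1),
\]
where the constant depends only on $p_g$. For $d\gg0$, the right hand side exceeds $2\kappa\lvert\beta_0\rvert d\ge\kappa\lvert\beta\rvert$.
\end{proof}

\end{document}
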